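\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{MainTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\VV}{{\mathbb{V}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\bM}{\bar{M}}
\newcommand{\bH}{\bar{H}}
\newcommand{\bcH}{\bar{\mathcal{H}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hur}{\operatorname{Hur}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\PGL}{\operatorname{PGL}}
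\newcommand{\Proof}{\noindent{\sl Proof.}\quad}
\newcommand{\QED}{\unskip\nobreak\hfill$\Box$\par\medskip}

\begin{document}

\title[The $\QQ$-Picard group of curves with a pencil]
{The $\QQ$-Picard group of the moduli space of curves \\
with a pencil of any degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moriwaki proved, in every characteristic, that all divisors on the moduli
space of pointed stable curves are tautological and that the cycle map in
degree two is bijective. We show that this is the top case of a statement
about the whole filtration by gonality. In characteristic zero or greater
than $d$, the $\QQ$-Picard group of the space of pointed admissible
coverings of degree $d$ is generated by boundary classes, its cycle map is
bijective, and every divisor on the $d$-gonal locus is a tautological cycle.
In particular, the Picard rank conjecture for Hurwitz spaces holds in every
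degree and genus.
\end{abstract}

\maketitle

\section*{Introduction}

Fix an algebraically closed field $k$, and write $\bM_{g,n}$ for the moduli
space of $n$-pointed stable curves of genus $g$ over $k$. Moriwaki \cite{Mo}
carried Harer's theorem over to positive characteristic: the tautological
classes span $\Pic(\bM_{g,n})_\QQ$, and the cycle map identifies
$\Pic(\bM_{g,n})\otimes\QQ_\ell$ with $H^2_{et}(\bM_{g,n},\QQ_\ell)$.
The purpose of this note is to extend this theorem from the whole moduli
space to the curves of any given gonality.

Let $d\geq 2$ and $g,n\geq 0$ be integers with $(d,g)\neq(2,0)$. We denote by
$H_{d,g,n}$ the moduli space of simply branched coverings of degree $d$ of a
smooth rational curve by a smooth connected curve $C$ of genus $g$, together
with $n$ points of $C$ lying in distinct unramified fibers. Let $\bH_{d,g,n}$
be its normal compactification by admissible coverings (see
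\S\S\ref{subsec:admissible}). If $2g-2+n>0$, forgetting the covering gives a
morphism
\[
\varphi : \bH_{d,g,n} \to \bM_{g,n}.
\]
Its image $\bM^{\,d}_{g,n}$ is called {\em the $d$-gonal locus}. It is all of
$\bM_{g,n}$ when $2d\geq g+2$, and has codimension $g+2-2d$ otherwise.
Our result is the following.

\begin{MainTheorem}[cf.\ Theorem~\ref{thm:main} and Corollary~\ref{cor:gonal}]
Assume that the characteristic of $k$ is zero or greater than $d$.
\begin{enumerate}
\item
The boundary divisors generate $\Pic(\bH_{d,g,n})_\QQ$, so that
$\Pic(H_{d,g,n})_\QQ=0$. For each prime $\ell$ invertible in $k$, the cycle
map
\[
\Pic(\bH_{d,g,n})\otimes\QQ_\ell \to H^2_{et}(\bH_{d,g,n},\QQ_\ell)
\]
is bijective.
\item
If $2g-2+n>0$, every Weil divisor on $\bM^{\,d}_{g,n}$ has a tautological
class in the rational Chow ring of $\bM_{g,n}$.
\end{enumerate}
\end{MainTheorem}

The case $2d\geq g+2$ gives back Moriwaki's theorem in all characteristics
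(Remark~\ref{rem:recover}). Of that theorem, our proof uses only the case
$g\leq 3$ over $\CC$. It has been refined before in other directions:
Fringuelli and Viviani \cite{FV} gave an integral version away from
characteristic two, and Canning, Larson and Payne \cite{CLP} showed that
$H^4(\bM_{g,n})$ is tautological.

The equality $\Pic(H_{d,g,0})_\QQ=0$ over $\CC$ is known as {\em the Picard
rank conjecture} (see Diaz--Edidin \cite{DE} and Harris--Morrison \cite{HM}).
For $d>2g-2$ it is a form of Harer's theorem (\cite{Moc}, \cite{DE}).
It was proved by Deopurkar and Patel \cite{DP} for $d\leq 5$, by Mullane
\cite{Mu} for $d>g-1$, and by Landesman and Levy \cite{LL} for $g$
sufficiently large in terms of $d$. The theorem above has no restriction on
$d$, $g$ or $n$. We do not know how to remove the hypothesis on the
characteristic for general $d$, since wild ramification then occurs.

Here is a sketch of the proof. By reduction modulo $p$, as in \cite{Mo}, it
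is enough to show that the pure part of $H^1$ and $H^2$ of a complex Hurwitz
space vanishes. We allow arbitrary ramification at infinity and remove the
branch points one at a time, using the spectral sequence of a complex of
arcs. Such a spectral sequence was introduced for Hurwitz spaces by
Ellenberg, Venkatesh and Westerland \cite{EVW}. Following Harer's treatment
of mapping class groups \cite{Ha}, we keep only those systems of arcs which
do not disconnect the covering surface. The two lowest rows of the spectral
sequence then turn out to be exact, in the range we need, as soon as
$g\geq 4$, however large $d$ is. This reduces the problem to $g\leq 3$, where
the Hurwitz space can be described by means of a vector bundle on a moduli
space of pointed curves. The argument works for $d\geq 5$; for $d=3,4$ we
rely on \cite{DP}.

\section{Notations and conventions}

Until Section~\ref{sec:main} we work over $\CC$, and homology and cohomology
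have rational coefficients.

\subsection{}
\label{subsec:pure}
For a smooth variety or Deligne--Mumford stack $X$, we set
$P^i(X)=W_iH^i(X)$. This is the image of $H^i$ of any smooth
compactification, and it is preserved by algebraic pull-backs. Let
$U\subset X$ be dense and open, and let $E_1,\ldots,E_m$ be the components of
$X\setminus U$ of codimension one. Then $P^1(X)=P^1(U)$, and there are exact
sequences
\[
\QQ^m \to P^2(X) \to P^2(U) \to 0, \qquad
0 \to H^1(X) \to H^1(U) \to \QQ^m \to H^2(X).
\]
The maps out of $\QQ^m$ are given by the classes of the $E_j$, and the map
into $\QQ^m$ is evaluation on their meridians.

\subsection{}
\label{subsec:hur}
Let $\mathcal T$ be the set of transpositions in $S_d$. For $\omega\in S_d$,
let $r=r(\omega)$ be the number of its cycles, fixed points included. Put
\[
X(b,\omega)=\{(t_1,\ldots,t_b)\in\mathcal T^b \mid
\text{$t_1\cdots t_b=\omega$ and $t_1,\ldots,t_b$ generate $S_d$}\}.
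\]
The braid group $B_b$ acts on this set through the {\em Hurwitz moves}
$(x,y)\mapsto(y,y^{-1}xy)$ on adjacent entries. We denote by $\Hur(b,\omega)$
the corresponding finite \'etale covering of the space $\Conf_b$ of $b$
distinct unordered points of $\CC$. It parametrizes connected simply branched
coverings of $\CC$ with labelled sheets and monodromy $\omega$ along a large
circle. Their genus $g=g(b,\omega)$ is given by
\[
b=2g-2+d+r.
\]
We shall use the theorem of Clebsch, Hurwitz and Kluitmann \cite{Kl}:
{\em for $d\geq2$, the set $X(b,\omega)$ is non-empty if and only if
$g(b,\omega)$ is a non-negative integer, and then it is a single
$B_b$-orbit.}

\subsection{}
\label{subsec:drop}
If $\pi$ is a product of $p$ transpositions, then
$g-p\leq g(b-p,\omega\pi^{-1})\leq g$. The lower bound is attained only if
$r(\omega\pi^{-1})=r(\omega)+p$. In this case each cycle of $\pi$ lies in a
cycle of $\omega$ and carries the induced cyclic order (cf.\ \cite{Bi}), so
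that $\pi$ is determined by its orbits. Hence: {\em if $\pi\neq\pi'$ are
products of $p$ transpositions having the same orbits, then
$g(b-p,\omega\pi^{-1})$ or $g(b-p,\omega\pi'^{-1})$ is at least $g-p+1$.}

\subsection{}
\label{subsec:loops}
Take a point of $\Hur(b,\omega)$ and an embedded arc which joins two branch
points and misses the others. Its ends determine two transpositions. If they
do not commute, the cube of the half twist about the arc lifts to a loop in
$\Hur(b,\omega)$, called a {\em triple loop}. If they are disjoint, the square
lifts to a {\em double loop}. These loops have images $3$ and $2$ in
$H_1(\Conf_b)=\QQ$.

For $d\geq4$, both kinds of loops exist whenever $\Hur(b,\omega)$ is
non-empty. Indeed, Hurwitz moves bring any chosen entries of a tuple to the
front without changing them. The entries are the edges of a connected graph
on $d$ vertices, so two of them do not commute. If no two are disjoint, the
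graph is a star, and a move on two of three distinct edges produces an edge
disjoint from the third.

\subsection{}
\label{subsec:Mgn}
Let $\cM_{g,r}$ be the moduli stack of smooth $r$-pointed curves. We need the
following facts for $g\leq3$ (cf.\ \cite{AC}, \cite{Mo}). The group
$P^1(\cM_{g,r})$ is zero, and $P^2(\cM_{g,r})$ is spanned by
$\lambda,\psi_1,\ldots,\psi_r$. If $g\geq 2$, then $H^1(\cM_{g,r})=0$ and
$\psi_1,\ldots,\psi_r$ are linearly independent. If $g=3$, then so are
$\lambda,\psi_1,\ldots,\psi_r$.

\subsection{}
\label{subsec:admissible}
Put $b=2g+2d-2$. By \cite{ACV}, the normalization of the stack of admissible
coverings of degree $d$ of $(b+n)$-pointed stable curves of genus $0$ is a
smooth and proper Deligne--Mumford stack over $\ZZ[1/d!]$. Take the open and
closed substack of connected coverings which are simply branched over the
first $b$ points and unramified over the last $n$. Pass to the finite \'etale
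covering on which a preimage of each of the last $n$ points is chosen, and
form the quotient stack by $S_b$. The result $\bcH_{d,g,n}$ is again smooth
and proper over $\ZZ[1/d!]$. We denote by $\cH_{d,g,n}$ the open substack of
smooth coverings, and by $\bH_{d,g,n}$ and $H_{d,g,n}$ the coarse spaces over
$k$. The space $\bH_{d,g,n}$ is normal, $\QQ$-factorial and finite over
$\bM_{0,b+n}/S_b$.

\section{A spectral sequence for connected coverings}

For $t\in\mathcal T$, let $s_t:\Hur(b-1,\omega t)\to\Hur(b,\omega)$ be the
continuous map which adds a branch point with monodromy $t$ far to the right.
This section is devoted to the following theorem.

\begin{Theorem}
\label{thm:ss}
Assume that $\Hur(b,\omega)$ is non-empty.
\begin{enumerate}
\item
There is a first quadrant homological spectral sequence with
\[
E^1_{p,q}=\bigoplus_{(t_1,\ldots,t_p)\in\mathcal T^p}
H_q\bigl(\Hur(b-p,\ \omega(t_1\cdots t_p)^{-1})\bigr)
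\]
and $E^\infty_{p,q}=0$ for $p+q\leq b-d$. The differential $d^1$ is an
alternating sum of $p$ face maps. The $i$-th face map omits $t_i$ from the
index, and is induced by extending coverings from a disc to a larger disc
with one more branch point. For $p=1$ it is induced by $s_{t_1}$.
\item
The map $s_t^*$ sends $P^i(\Hur(b,\omega))$ into $P^i(\Hur(b-1,\omega t))$.
\end{enumerate}
\end{Theorem}

\Proof
Let $\Delta$ be a closed disc, $S$ a set of $b$ interior points, and $O$ a
non-empty finite subset of $\partial\Delta$. Let $A=A(\Delta,S,O)$ be the
simplicial complex whose vertices are the isotopy classes of arcs from $O$ to
$S$ with interior disjoint from $S\cup\partial\Delta$. A set of vertices spans
a simplex if it is represented by arcs which meet only in $O$. By Hatcher--Wahl
\cite[Proposition~7.2]{HW}, $A$ is $(b-2)$-connected.

Consider a covering of $\Delta$ of degree $d$, not necessarily connected,
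which is simply branched over $S$. For a simplex $\sigma$, let $m(\sigma)$ be
the number of connected components of its restriction to the disc cut along
$\sigma$. The simplices with $m(\sigma)=m(\emptyset)$ form a subcomplex $Y$
of $A$.

\begin{Lemma}
\label{lem:connected}
$Y$ is $(\beta-2)$-connected, where $\beta=b-d+m(\emptyset)$.
\end{Lemma}

\Proof
We use induction on $b$, the case $b=0$ being trivial. To a simplex $\sigma$
we attach a graph $\Gamma_\sigma$. Its vertices are the components of the
covering over the cut disc. Each arc of $\sigma$ gives one edge, which joins
the components containing the two sheets that meet over the end of the arc.
For $\sigma'\subset\sigma$, the graph $\Gamma_{\sigma'}$ is obtained from
$\Gamma_\sigma$ by contracting the edges not in $\sigma'$. In particular,
$\sigma\in Y$ if and only if all edges of $\Gamma_\sigma$ are loops.

Call a non-empty simplex {\em bad} if its graph has no loop. For any
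$\sigma$, the arcs which are not loops of $\Gamma_\sigma$ form a face. This
face is bad unless it is empty, and it contains every bad face of $\sigma$.
Thus $Y$ consists of the simplices without bad faces, and the join of two bad
faces of a simplex is bad. For a bad simplex $\sigma$, let $G_\sigma$ be the
complex of those $\tau$ in the link of $\sigma$ for which all bad faces of
$\sigma*\tau$ lie in $\sigma$. In this situation the link argument of
Hatcher--Vogtmann \cite[\S2.1]{HV} says that $Y$ is $N$-connected, provided
that $A$ is $N$-connected and every $G_\sigma$ is $(N-\dim\sigma)$-connected.

Now $\tau\in G_\sigma$ if and only if $m(\sigma*\tau)=m(\sigma)$. Hence
$G_\sigma$ is the complex $Y$ of the covering over the cut disc, with $O$
replaced by its preimage. This covering has $b-\dim\sigma-1$ branch points,
and it has $m(\sigma)\geq m(\emptyset)+1$ components. By induction $G_\sigma$
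is $(\beta-\dim\sigma-2)$-connected. Since $\beta\leq b$, we may take
$N=\beta-2$.
\QED

We now prove (1). Let $O$ be a single point. For $x\in X(b,\omega)$, let
$Y_x\subset A$ be the complex of the corresponding covering. Form the direct
sum of the augmented chain complexes of the $Y_x$, placing the simplices with
$p$ vertices in degree $p$. This is a complex of $B_b$-modules, and it is
exact in degrees at most $b-d$ by Lemma~\ref{lem:connected}. We take its
hyperhomology spectral sequence.

The arcs of a simplex are ordered at $O$. The group $B_b$ is transitive on
the simplices of $A$ with $p$ vertices, and the stabilizer of the last $p$
arcs of the standard system is $B_{b-p}$. This simplex lies in $Y_x$ exactly
when the first $b-p$ entries of $x$ generate $S_d$. Shapiro's lemma now gives
the stated $E^1$-term, $t_i$ being the monodromy along the $i$-th arc. This
monodromy is unchanged when another arc is forgotten, whence the description
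of the face maps.

\medskip
(2) Let $Q=\{(S,z)\in\Conf_{b-1}\times\PP^1\mid z\notin S\}$. Pull back
$\Hur(b,\omega)$ to $\{z\neq\infty\}$ by $(S,z)\mapsto S\cup\{z\}$, and let
$\tilde Q$ be the normalization of $Q$ in this covering. Since the branch
divisor $\{z=\infty\}$ is smooth, $\tilde Q$ is smooth, and the reduced
preimage $\tilde Q_\infty$ of this divisor is finite \'etale over
$\Conf_{b-1}$. The pull-back of a class $\alpha\in P^i(\Hur(b,\omega))$
extends to a class $\tilde\alpha\in P^i(\tilde Q)$.

The map $s_t$ factors through $\tilde Q\setminus\tilde Q_\infty$. Letting the
new branch point tend to $+\infty$, we get a homotopy in $\tilde Q$ to a map
$s:\Hur(b-1,\omega t)\to\tilde Q_\infty$ over $\Conf_{b-1}$. Being a map of
finite \'etale coverings, $s$ is algebraic. Therefore
$s_t^*\alpha=s^*\tilde\alpha$ belongs to $P^i$.
\QED

\section{Coverings with one non-simple branch point}

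Let $\sigma\in S_d$ be a $3$-cycle ({\em type} $3$) or a product of two
disjoint transpositions ({\em type} $2$). A {\em special tuple} of this type
is a tuple $(t_1,\ldots,t_{b-2},\sigma)$ with $t_i\in\mathcal T$ which has
product $\omega$ and generates a transitive group. Two such tuples are
{\em equivalent} if they are related by Hurwitz moves and their inverses.

\begin{Theorem}
\label{thm:special}
If $d\geq5$ and $g(b,\omega)\geq2$, then any two special tuples of the same
type are equivalent. Consequently, all triple loops have the same class
$u_3\in H_1(\Hur(b,\omega))$, and all double loops have the same class $u_2$.
\end{Theorem}

\Proof
Two Hurwitz moves on the last two entries give the move
\begin{equation}
\label{eqn:move}
(t,\sigma)\longmapsto(t',\ t'\sigma t'),\qquad t'=\sigma^{-1}t\sigma.
\end{equation}
Its inverse sends $(t,\sigma)$ to a pair with second entry $t\sigma t$.
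We say that a special tuple is {\em full} if $t_1,\ldots,t_{b-2}$ generate
$S_d$.

\begin{Lemma}
\label{lem:full}
Every special tuple is equivalent to a full one.
\end{Lemma}

\Proof
Suppose that the group generated by the $t_i$ has more than one orbit. We
show how to decrease the number of orbits. Call an orbit $A$ {\em thick} if
at least $|A|$ of the $t_i$ are supported in it. Since $b-2\geq d$, there is a
thick orbit $A$. The entries supported in $A$ commute with the other $t_i$,
so we can place them next to $\sigma$. Let $\omega_A$ be their product, and
$g_A$ the genus of the connected covering of degree $|A|$ which they define.
Thickness means that $g_A\geq1$ or that $\omega_A$ has at least two cycles
on $A$.

Say that a transposition $t=(i\ j)$ of $A$ is {\em available} if these entries
can be moved so that the last one is $t$ and the others are still transitive
on $A$. By \S\S\ref{subsec:hur}, this holds if $g_A\geq1$, or if $i$ and $j$
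lie in different cycles of $\omega_A$. Hence the available transpositions form
a connected graph on $A$. For an available $t$, the move \eqref{eqn:move}
replaces $t$ by the transposition of $\sigma^{-1}(i)$ and $\sigma^{-1}(j)$
without disconnecting $A$. So some such move decreases the number of orbits,
unless $\sigma^{-1}(A)$ lies in a single orbit $B$.

In the latter case $B\neq A$ by transitivity. As $|A|\geq2$, this forces
$\sigma$ to be of type $2$, with $|A|=2$ and with support
$A\cup\sigma^{-1}(A)$. By transitivity again, $A$ and $B$ are the only orbits,
and $|B|=d-2\geq3$. The move \eqref{eqn:move} transfers one entry from $A$ to
$B$, and so makes $B$ thick. We now repeat the argument with $B$ in place of
$A$. Since $|B|\geq3$, the exceptional case does not occur again.
\QED

Let us return to Theorem~\ref{thm:special}. Since $g\geq2$,
\S\S\ref{subsec:hur} and \S\S\ref{subsec:drop} show that, for every $\sigma$,
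full tuples ending in $\sigma$ exist and are all equivalent. Let $t$ be a
transposition whose support meets that of $\sigma$ in exactly one point, and
put $\sigma'=t\sigma t$. Then $t\sigma$ and $t\sigma'=\sigma t$ are distinct
and have the same orbits. By \S\S\ref{subsec:drop}, after possibly exchanging
$\sigma$ and $\sigma'$, the set $X(b-3,\omega(t\sigma)^{-1})$ contains a tuple
$x$. The inverse of \eqref{eqn:move} takes the full tuple $(x,t,\sigma)$ to a
full tuple ending in $\sigma'$. Because $d\geq5$, any two permutations of the
given type are linked by a chain of such conjugations. Together with
Lemma~\ref{lem:full}, this proves the first assertion.

Up to free homotopy, a triple or double loop comes from the standard arc
joining the last two branch points. Multiplying the last two entries gives a
special tuple. Hurwitz moves on it are induced by braids which carry this arc
along, and the half twist about the arc is transitive on the factorizations
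of $\sigma$ into two transpositions. Thus equivalent special tuples give
freely homotopic loops.
\QED

\section{Coverings of genus at most three}

Here we treat the initial cases of our induction.

\begin{Proposition}
\label{prop:base}
Let $g=g(b,\omega)\leq3$ and $2g-2+r>0$.
\begin{enumerate}
\item
If $d\geq5$, then $P^i(\Hur(b,\omega))=0$ for $i=1,2$. The same holds if
$\omega=1$, $d\geq3$ and $g\leq2$.
\item
If $d\geq5$ and $g\in\{2,3\}$, then $H_1(\Hur(b,\omega))$ is spanned by $u_2$
and $u_3$. If $g=3$, then moreover $2u_3=3u_2$.
\end{enumerate}
\end{Proposition}

\Proof
Let $\mu_1,\ldots,\mu_r$ be the lengths of the cycles of $\omega$. Put
$\cM=\cM_{g,r}$ and $D=\sum\mu_ip_i$, where $p_1,\ldots,p_r$ are the marked
points. Since $d\geq2g-1$, the spaces $H^0(C,\OO(D))$ form a vector bundle $V$
on $\cM$. The leading coefficient of $f\in H^0(C,\OO(D))$ at $p_i$ is an
element $a_i(f)$ of $T_i^{\otimes\mu_i}$, where $T_i$ is the tangent line at
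$p_i$. We set
\[
\bar Z=\{(C,p_1,\ldots,p_r,f,v_1,\ldots,v_r)\mid
v_i\in T_i,\ v_i^{\otimes\mu_i}=a_i(f)\},
\]
and let $Z\subset\bar Z$ be the open set on which no $v_i$ vanishes. Then
$\bar Z$ is a finite flat covering of $V$ with group $G=\prod\ZZ/\mu_i\ZZ$,
and $Z$ is \'etale over $V$. To choose the $v_i$ is to label the sheets of $f$
near infinity. Therefore $\Hur(b,\omega)$ is the open subset of $Z$ on which
$f$ has $b$ distinct finite critical values.

Put $I=\{i\mid\mu_i\geq2\}$ and $D'=D-\sum_{i\in I}p_i$. Under our hypotheses
$\deg D'\geq3\geq g$, so the open substack $\cM^\circ\subset\cM$ on which
$H^1(\OO(D'))=0$ is dense. Over $\cM^\circ$ the linear forms $a_i$ ($i\in I$)
are independent. Hence $\bar Z|_{\cM^\circ}$ is a bundle of affine spaces
over the vector bundle $\bigoplus_{i\in I}T_i$, and
\begin{equation}
\label{eqn:affine}
H^*(\bar Z|_{\cM^\circ})=H^*(\cM^\circ).
\end{equation}
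We also note that
\begin{equation}
\label{eqn:codim}
\parbox{0.8\textwidth}{an effective divisor $\sum m_ip_i$ of degree at least
$4$ is non-special outside a locus of codimension at least two in $\cM$.}
\end{equation}
Indeed, it can be special only if $g=3$ and it is canonical, and the strata
of canonical divisors have codimension $g-1$.

\medskip
(1) First we claim that $\bar Z|_W$ is irreducible for each prime divisor
$W\subset\cM\setminus\cM^\circ$. By \eqref{eqn:codim}, such a divisor exists
only if $g=3$ and $\deg D'=3$, that is, if $\mu$ is $(2,2,2)$, $(3,2)$ or
$(2,2,1)$. By \eqref{eqn:codim} for $D-p_i$, no $a_i$ vanishes identically on
$V|_W$. We apply Kummer theory to the function field of $V|_W$.

For $(2,2,2)$, the forms $a_i$ are pairwise non-proportional by
\eqref{eqn:codim} for $D-p_i-p_j$, which suffices. For $(3,2)$, the exponents
are coprime, which also suffices. For $(2,2,1)$, a general point of $W$ is a
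plane quartic with a differential $\eta$ whose divisor is $p_1+p_2+p_3+q$. The
residue theorem for $f\eta$ gives $c_1a_1+c_2a_2=0$, where $c_i$ is the
derivative of $\eta$ at $p_i$. Along the divisor $q=p_1$ of $W$, the
coefficient $c_1$ has a simple zero and $c_2$ has none. So $a_1/a_2$ is not a
square, and the claim follows.

The morphism $Z\to\cM$ is smooth. By the claim, the divisors of $Z$ lying
over $\cM\setminus\cM^\circ$ are pulled back from $\cM$. Hence
\S\S\ref{subsec:pure}, \S\S\ref{subsec:Mgn} and \eqref{eqn:affine} show that
$P^1(Z)=0$ and that $P^2(Z)$ is spanned by $\lambda,\psi_1,\ldots,\psi_r$. The
classes $\psi_i$ vanish on $Z$ because $v_i$ trivializes $T_i$.

It remains to see that $\lambda$ vanishes on $\Hur(b,\omega)$. On the
universal curve, let $K$ be the relative canonical class and $R$ the zero
divisor of $df$. Then $K=R-\sum(\mu_i+1)p_i$, so $K|_R=R|_R$. As $R$ is
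\'etale over the base, we also have $K|_R=-R|_R$. Thus $K|_R=0$, and the
push-forward of $K^2$, which is $12\lambda$, equals
$-\sum(\mu_i+1)\psi_i=0$.

\medskip
(2) Let $V'\subset V$ be the locus of non-constant functions, and
$N\subset\bar Z$ its preimage. The complement of $V'$ has codimension
$d-g\geq2$, so that $H^i(V')=H^i(\cM)$ for $i\leq2$.

The divisors $V_i=\{a_i=0\}$ of $V'$ are smooth and cross normally. To see
this, suppose that $a_j(f)=0$ for $j\in J$, and put $D_J=D-\sum_{j\in J}p_j$.
Along the fiber of $V$, the differential of $(a_j)_{j\in J}$ has cokernel
$H^1(\OO(D_J))$. The induced map from the tangent space
$H^1(T_C(-\sum p_i))$ of $\cM$ to this cokernel is given by
$df:T_C(-\sum p_i)\to\OO(D_J)$. It is surjective, because $df$ is a non-zero
map of line bundles. In particular, $N$ is smooth.

Each $V_i$ is irreducible, by \eqref{eqn:codim} for $D-p_i$. It meets every
$V_j$, since there are functions with polar divisor $D-p_i-p_j$ on suitable
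curves, by \S\S\ref{subsec:hur}. Thus the $a_j$ ($j\neq i$) cut out on $V_i$
non-empty reduced divisors without common components. By Kummer theory, the
divisor $\{v_i=0\}$ of $N$ is irreducible. Its class is $-\psi_i$.

Next, $H^1(N)$ injects into $H^1(N|_{\cM^\circ})$, which equals
$H^1(\cM^\circ)$ by \eqref{eqn:affine}. So $G$ acts trivially on it, and
$H^1(N)=H^1(V')=H^1(\cM)=0$. Moreover, $H^2(\cM)=H^2(V')$ injects into
$H^2(N)$.

The map which sends a point of $Z$ to its branch divisor is quasi-finite, and
$\dim Z=b$. Hence a general point of a divisor in $Z\setminus\Hur(b,\omega)$
has exactly $b-1$ finite branch points, and is described by a special tuple.
By Theorem~\ref{thm:special} there are exactly two such divisors, and their
meridians are $u_2$ and $u_3$. By \S\S\ref{subsec:pure},
\[
H^1(\Hur(b,\omega))=\operatorname{Ker}\bigl(\QQ^r\oplus\QQ^2\to H^2(N)\bigr).
\]
This map is injective on $\QQ^r$, as the $\psi_i$ are independent. So a class
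in $H^1(\Hur(b,\omega))$ is determined by its values on $u_2$ and $u_3$, which
is the first assertion. By (1), the image of the map also contains $\lambda$.
If $g=3$, its rank is therefore at least $r+1$, and
$\dim H_1(\Hur(b,\omega))\leq1$. Comparing the images in $H_1(\Conf_b)$, we
get $2u_3=3u_2$.
\QED

\section{Vanishing of the pure cohomology}

We can now pass to arbitrary genus.

\begin{Theorem}
\label{thm:vanishing}
Let $d\geq5$, and let $g=g(b,\omega)$ be a non-negative integer with
$2g-2+r>0$. Then
\[
P^1(\Hur(b,\omega))=P^2(\Hur(b,\omega))=0.
\]
If $g\geq3$, then $H_1(\Hur(b,\omega))$ is spanned by $u_2$, and
$2u_3=3u_2$.
\end{Theorem}

\Proof
We use induction on $b$. By Proposition~\ref{prop:base}, we may assume that
$g\geq4$. Consider the spectral sequence of Theorem~\ref{thm:ss}. By the
{\em genus} of an index $(t_1,\ldots,t_p)$ we mean
$g(b-p,\omega(t_1\cdots t_p)^{-1})$; it is at least $g-p$.

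Let $C_p$ be the vector space with basis $\mathcal T^p$ ($p\geq0$), and let
$\partial$ be the alternating sum of the maps omitting an entry. The complex
$(C_\bullet,\partial)$ is exact: inserting a fixed transposition in front is a
contracting homotopy.

\begin{Lemma}
\label{lem:rows}
$E^2_{2,0}=E^2_{3,0}=E^2_{2,1}=0$.
\end{Lemma}

\Proof
For $p\leq4$ all indices have non-negative genus, so $E^1_{p,0}=C_p$ by
\S\S\ref{subsec:hur}. This gives the first two equalities.

Let $L$ be a vector space with basis $e_2,e_3$, and put $\rho=2e_3-3e_2$. For
$p\leq2$ all indices have genus at least $2$. By Proposition~\ref{prop:base}
and the induction hypothesis, $e_j\mapsto u_j$ defines surjections
\[
\phi_p:C_p\otimes L\to E^1_{p,1}\qquad(p=1,2).
\]
They annihilate $\mathbf t\otimes\rho$ for each index $\mathbf t$ of genus at
least $3$. In particular, $\operatorname{Ker}\phi_1=C_1\otimes\rho$. We define
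$\phi_3$ in the same way, by choosing a double loop and a triple loop for each
index (\S\S\ref{subsec:loops}). Face maps send double loops to double loops
and triple loops to triple loops. Hence $\phi_1,\phi_2,\phi_3$ commute with
the differentials, by Theorem~\ref{thm:special}.

Let $C_2'\subset C_2$ be spanned by the indices of genus at least $3$. If
$t,t'\in\mathcal T$ do not commute, then $tt'$ and $t't$ are distinct and have
the same orbits. So $(t,t')$ or $(t',t)$ lies in $C_2'$, by
\S\S\ref{subsec:drop}. Any two transpositions are linked by a chain of
non-commuting pairs. Therefore
\[
\partial C_2'=\operatorname{Ker}(\partial:C_1\to C_0).
\]

Now let $z\in E^1_{2,1}$ be a cycle, and write $z=\phi_2(\tilde z)$. Then
$\partial\tilde z=y\otimes\rho$ for some $y\in C_1$ with $\partial y=0$.
Choose $y'\in C_2'$ with $\partial y'=y$. The element
$\tilde z-y'\otimes\rho$ is another lift of $z$. It is a cycle of the exact
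complex $C_\bullet\otimes L$, so it equals $\partial w$ for some $w$. Thus
$z=d^1\phi_3(w)$.
\QED

Since $b-d=2g-2+r\geq2$, we have $E^\infty_{0,1}=E^\infty_{0,2}=0$. By
Lemma~\ref{lem:rows}, the only non-zero differential into these positions is
$d^1$. In other words,
\[
\bigoplus_{t\in\mathcal T}H_q(\Hur(b-1,\omega t))\to H_q(\Hur(b,\omega))
\]
is surjective for $q=1,2$. The spaces on the left have genus at least $3$.
Taking $q=1$ and using Theorem~\ref{thm:special}, we get the assertion on
$H_1$. By duality and Theorem~\ref{thm:ss}(2), $P^q(\Hur(b,\omega))$ injects
into $\bigoplus_tP^q(\Hur(b-1,\omega t))$, which is zero by induction.
\QED

\section{The $\QQ$-Picard group and divisors on the gonality loci}
\label{sec:main}

From now on, $d\geq2$, $g,n\geq0$, $(d,g)\neq(2,0)$ and $b=2g+2d-2$, and $k$
is an algebraically closed field in which $d!$ is invertible.

\begin{Theorem}
\label{thm:main}
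$\Pic(\bH_{d,g,n})_\QQ$ is generated by the boundary divisors, and
$\Pic(H_{d,g,n})_\QQ=0$. For each prime $\ell$ invertible in $k$, the cycle
map
\[
\Pic(\bH_{d,g,n})\otimes\QQ_\ell\to H^2_{et}(\bH_{d,g,n},\QQ_\ell)
\]
is bijective.
\end{Theorem}

\Proof
The proof rests on two lemmas.

\begin{Lemma}
\label{lem:pointed}
Over $\CC$, we have $P^i(\cH_{d,g,n})=0$ for $i=1,2$.
\end{Lemma}

\Proof
Let $\cH$ be the stack of simply branched maps of degree $d$ and genus $g$ to
a fixed $\PP^1$. Let $\cC\to\cH$ be the universal curve, and $\VV$ the local
system of its first cohomology groups. Let $\cH_n$ be the open substack of the
fiber power $\cC^n$ on which the points lie in distinct unramified fibers. It
is a $\PGL_2$-torsor over $\cH_{d,g,n}$. As $\PGL_2$ is connected and
$H^1(\PGL_2)=0$, pull-back is injective on $H^1$ and $H^2$. So it suffices to
show that $P^i(\cH_n)=0$.

The branch divisor defines a map from $\cH$ to the complement of the
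discriminant in $\PP^b$. Hence the hyperplane class $h$ of $\PP^b$ vanishes on
$\cH$. Let $A\in H^2(\cC)$ be the class of a fiber of $\cC\to\PP^1$, and $K$
the relative canonical class. The divisor of ramified fibers has class $bA+h$,
and the ramification divisor has class $K+2A$. Thus $A=K=0$ on $\cH_1$.

\medskip
(a) Suppose that $n\leq1$, and that $d\geq5$, $d=2$ or $g\leq2$. Then
$P^i(\Hur(b,1))=0$. This follows from Theorem~\ref{thm:vanishing}, from the
equality $\Hur(b,1)=\Conf_b$ for $d=2$, and from
Proposition~\ref{prop:base}(1). Now $[\Hur(b,1)/S_d]$ is the open substack of
$\cH$ on which $\infty$ is not a branch point. Its complement is dominated by
$\Hur(b-1,t)$ for a transposition $t$. So the complement is irreducible, and
its class is a multiple of $h$. Hence $P^i(\cH)=0$.

Similarly, every fiber of $\cH_1\to\PP^1$ is isomorphic to the irreducible
stack $F=[\Hur(b,1)/S_{d-1}]$ and has class $A=0$. The complement of one fiber
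is $F\times\mathbb A^1$. Hence $P^i(\cH_1)=0$.

\medskip
(b) Suppose that $n\leq1$, $d\in\{3,4\}$ and $g\geq3$. By Casnati--Ekedahl
\cite{CE}, a covering embeds in a scroll $\Sigma=\PP(\mathcal E)$ over
$\PP^1$, where $\mathcal E$ has rank $d-1$ and degree $g+d-1$, and $\OO(1)$
restricts to the class $K+2A$. It is the zero locus of a section of
\[
\mathcal N=\OO(3)\otimes\det\mathcal E^\vee\quad(d=3),\qquad
\mathcal N=\OO(2)\otimes\mathcal F^\vee\quad(d=4),
\]
where $\mathcal F$ is a bundle of rank $2$ and degree $g+3$ on $\PP^1$. Take
$\mathcal E$ and $\mathcal F$ balanced. Then $\mathcal N$ is globally
generated, because $3\lfloor(g+2)/2\rfloor\geq g+2$ and
$2\lfloor(g+3)/3\rfloor\geq\lceil(g+3)/2\rceil$. So a general section defines
a smooth connected covering \cite{CE}. Balancedness is an open condition and
the stack of smooth coverings is irreducible. Hence a dense open subset
$U\subset H^0(\Sigma,\mathcal N)$ dominates $\cH$. The curve $\cC_U$ is open in
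a vector bundle over $\Sigma$. Thus it is rational, and $P^2(\cC_U)$ is spanned
by $A$ and $K$.

In particular $\cH$ and $\cC$ are unirational. So their $P^1$ vanishes, and
$P^2(\cH)$ is spanned by divisor classes. Since $\Pic(H_{d,g,0})_\QQ=0$ for
$d=3,4$ by \cite[Theorem~A]{DP}, we get $P^2(\cH)=0$. Let
$\alpha\in P^2(\cC)$. After subtracting a combination of $A$ and $K$, we may
assume that $\alpha$ vanishes on $\cC_U$. The image of $\pi_1(U)$ in
$\pi_1(\cH)$ has finite index, so $H^1(\cH,\VV)\to H^1(U,\VV)$ is injective.
By the Leray spectral sequence, $\alpha$ comes from $H^2(\cH)$. By strictness
of weights it comes from $P^2(\cH)=0$. Hence $P^2(\cC)$ is spanned by $A$ and
$K$, and $P^2(\cH_1)=0$.

\medskip
(c) Finally let $n\geq2$. Consider the tuple consisting of $2g+2$ copies of
$(1\ 2)$ followed by two copies of each of $(2\ 3),\ldots,(d-1\ d)$. The half
twists between its first $2g+2$ branch points act on $\VV$ by the transvections
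along a chain of curves spanning the homology. An endomorphism commuting with
these transvections is a scalar. So $H^0(\cH,\VV)=0$, and
$H^0(\cH,\VV\otimes\VV)$ is spanned by the intersection form. The Leray
spectral sequence of $\cC^n\to\cH$ degenerates. It follows that
$H^1(\cC^n)=H^1(\cH)$, and that $H^2(\cC^n)$ is spanned by the diagonals and
the pull-backs of $H^2(\cC)$. By strictness the same holds for $P^2$. The
diagonals miss $\cH_n$, and the projections map $\cH_n$ to $\cH_1$. Therefore
$P^i(\cH_n)=0$.
\QED

The second lemma is a version of Moriwaki's reduction modulo $p$.

\begin{Lemma}
\label{lem:reduction}
Let $\cX$ be a smooth and proper Deligne--Mumford stack over $\ZZ[1/m]$ whose
geometric fibers have projective coarse spaces. Assume that $\cX_\CC$ is
connected, that $H^1(\cX_\CC)=0$, and that $H^2(\cX_\CC)$ is spanned by
divisors $E_1,\ldots,E_s$ defined over $\bar\QQ$. Let $X$ be the coarse space
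of the fiber over an algebraically closed field in which $m\ell$ is
invertible. Then the specializations of the $E_j$ generate $\Pic(X)_\QQ$, and
$\Pic(X)\otimes\QQ_\ell\to H^2_{et}(X,\QQ_\ell)$ is bijective.
\end{Lemma}

\Proof
The closures of the $E_j$ are Cartier divisors on $\cX\otimes\OO_F$ for some
number field $F$. By smooth and proper base change for stacks
\cite[Proposition~3.1]{BE}, there are isomorphisms
$H^i_{et}(X,\QQ_\ell)\simeq H^i(\cX_\CC)\otimes\QQ_\ell$ compatible with Chern
classes. Thus $X$ is connected, $H^1_{et}(X,\QQ_\ell)=0$, and the
specializations of the $E_j$ span $H^2_{et}(X,\QQ_\ell)$.

As $X$ is normal and projective, $(\Pic^0_X)_{red}$ is an abelian variety. Its
$\ell$-adic Tate module vanishes, so it is trivial and $\Pic(X)$ is finitely
generated. The Kummer sequence now shows that the cycle map is injective. Both
assertions follow.
\QED

By Lemma~\ref{lem:pointed} and \S\S\ref{subsec:pure}, the stack $\bcH_{d,g,n}$
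satisfies the hypotheses of Lemma~\ref{lem:reduction}, with $m=d!$ and with
the boundary divisors as the $E_j$. Their specializations are supported on the
boundary. Finally, $\Pic(\bH_{d,g,n})_\QQ\to\Pic(H_{d,g,n})_\QQ$ is onto by
$\QQ$-factoriality. This proves Theorem~\ref{thm:main}.
\QED

\begin{Corollary}
\label{cor:gonal}
If $2g-2+n>0$, then every Weil divisor on $\bM^{\,d}_{g,n}$ has a tautological
class in the rational Chow ring of $\bM_{g,n}$.
\end{Corollary}

\Proof
Let $W$ be a prime divisor on $\bM^{\,d}_{g,n}$, and let $e$ be the dimension
of the general fiber of $\varphi$ over its image. All non-empty fibers have
dimension at least $e$, so some prime divisor $W'$ of the irreducible variety
$\bH_{d,g,n}$ maps onto $W$. Let $\xi$ be the pull-back to $\bH_{d,g,n}$ of an
ample class on $\bM_{0,b+n}/S_b$ defined over $\ZZ$. Then $\xi$ is ample, and
$\varphi_*(\xi^e\cdot W')$ is a positive multiple of $W$. By the proof of
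Theorem~\ref{thm:main}, $W'$ is a combination of specializations of boundary
divisors from characteristic zero. Tautological classes specialize to
tautological classes. So it suffices to show that $\varphi_*(\xi^e\cdot E)$ is
tautological for an irreducible boundary divisor $E$ in characteristic zero.

The target of a general covering in $E$ has two components, and over each of
them the covering has at most one non-simple branch point, the node. By
\S\S\ref{subsec:hur}, $E$ is therefore the whole locus of admissible coverings
with its discrete data: genera, degrees, markings, ramification over the node,
and gluing. The Chow ring of $\bM_{0,m}$ is spanned by boundary strata
\cite{Ke}, and the pull-back of a stratum is a combination of loci of the same
kind with more nodes. Hence $\xi^e\cdot E$ is a combination of such loci. Each
of them is obtained by gluing spaces of admissible coverings of genus zero
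curves, with prescribed ramification and possibly disconnected source. By
Faber--Pandharipande \cite{FP}, the fundamental classes of these spaces push
forward to tautological classes on the moduli spaces of the source curves.
Gluing and forgetting points preserve tautological classes, so we are done.
\QED

\begin{Remark}
\label{rem:recover}
Take $d$ with $2d\geq g+2$, so that $\varphi$ is surjective, and work over
$\CC$. Then $\alpha\mapsto\varphi_*(\xi^e\cdot\varphi^*\alpha)$ is
multiplication by a positive number on $H^*(\bM_{g,n})$. The above proofs
thus show that $H^1(\bM_{g,n})=0$ and that $H^2(\bM_{g,n})$ is tautological.
Lemma~\ref{lem:reduction} with $m=1$ now yields the main theorem of \cite{Mo}
over every algebraically closed field.
\end{Remark}

\begin{Remark}
Theorem~\ref{thm:vanishing} allows one fiber with arbitrary ramification. It
cannot be extended to two such fibers. Indeed, the coverings of genus one and
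degree $11$ which are totally ramified over $0$ and $\infty$ dominate the
modular curve $X_1(11)$. This curve has genus one, so $P^1$ does not vanish.
\end{Remark}

\end{document}
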